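# The conormal torus detects chirality and determines links in closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shende proved that knots in $\mathbb R^3$ with Legendrian isotopic conormal tori are isotopic or mirror images. We remove the mirror ambiguity and extend the result to all links. The same statement holds in every closed aspherical oriented 3-manifold. In every closed oriented 3-manifold, the conormal with its natural orientation determines the link up to orientation-preserving diffeomorphism. It determines the link up to isotopy if the manifold is irreducible, for example $S^3$. Examples in a lens space and in $S^1\times S^2$ show that the orientation cannot be forgotten in general.

## 1. Introduction

Let $M$ be $\mathbb R^3$ or a closed connected oriented 3-manifold. A link $L\subset M$ has a unit conormal bundle $\Lambda_L\subset S^*M$, which is a union of Legendrian tori. Let $X$ be the complement of an open $\varepsilon$-neighbourhood of $L$. The map
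$$e:\Lambda_L\to\partial X,\qquad e(x,\xi)=\exp_x(-\varepsilon\,\xi^\sharp)$$
is a diffeomorphism, and we use it to orient $\Lambda_L$. No orientation of $L$ is involved.

A *Legendrian isotopy* from $\Lambda_L$ to $\Lambda_{L'}$ is a smooth family of Legendrian embeddings $\phi_t:\Lambda_L\to S^*M$ such that $\phi_0$ is the inclusion and $\phi:=\phi_1$ has image $\Lambda_{L'}$. We call it *oriented* if $\phi$ preserves orientation. An isotopy of links induces an oriented Legendrian isotopy.

### Previous results

Shende [Sh] proved two theorems in $\mathbb R^3$.

* Knots with Legendrian isotopic conormal tori are isotopic **or mirror images**.
* Oriented **non-split** links are isotopic if their conormals are related by a Legendrian isotopy that is **assumed to preserve meridians and longitudes**.

Ekholm, Ng and Shende [ENS] reproved both statements for knots using holomorphic curves. To my knowledge these are the best results available. The theorem is still quoted with the mirror ambiguity in [OP] (2026). Shende's method has since been applied to a different problem, that of clean Lagrangian intersections [AO].

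The proofs in [Sh] and [ENS] use a point of $\mathbb R^3$ whose cosphere is disjoint from the isotopy. Shende explicitly leaves open what happens in $S^3$.

### New results

**Theorem A.** *Two links in $\mathbb R^3$ are isotopic if and only if their conormals are Legendrian isotopic. In particular, the conormal torus distinguishes every chiral knot from its mirror image.*

**Theorem B.** *Let $L,L'$ be links in a closed connected oriented 3-manifold $M$.*

1. *If there is an oriented Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$, then an orientation-preserving diffeomorphism of $M$ takes $L$ to $L'$. If moreover $M$ is irreducible, then $L$ and $L'$ are isotopic.*
2. *If $\pi_1M$ is neither finite nor virtually $\mathbb Z$, then every Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$ is oriented. In particular, Theorem A holds in every closed aspherical oriented 3-manifold.*
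3. *If $\pi_1M$ is finite, then a Legendrian isotopy preserves the orientation of all components or of none. At most two isotopy classes of links have conormals in a given Legendrian isotopy class.*

The diffeomorphism we construct acts on the homology of the boundary tori as $\phi$ does. An isotopy preserving meridians and longitudes is oriented. So Shende's parametrized theorem holds in $S^3$ as well as in $\mathbb R^3$, and it holds for split links.

**Theorem C.** *The word "oriented" cannot be removed from Theorem B(1).*

1. *In the lens space $L(7,2)$ there are two knots with Legendrian isotopic conormal tori that are not related by any diffeomorphism of $L(7,2)$.*
2. *In $S^1\times S^2$ the conormal of every closed braid is Legendrian isotopic to that of its mirror image. For some such knots, no orientation-preserving diffeomorphism takes the knot to its mirror image.*

I do not decide whether the second isotopy class allowed by B(3) ever occurs in $S^3$. For reducible $M$, I claim only a diffeomorphism, not an isotopy.

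### Method

The outline is Shende's: quantize the isotopy, recover the group ring of the complement, then use orderability and Waldhausen's theorem.

The new ingredient is an integer *shift* attached to each component of the link. Its parity records whether orientation is preserved (§3), by the same sign rule that underlies Kashiwara's characteristic cycles. Vanishing of the shift replaces the point at infinity (§4). That step combines a rank count with a truncation argument of the kind used for nearby Lagrangians in [FSS, Na]. In §5 we show that the shift either vanishes automatically or, when it is even, can be cancelled by a periodic flow. In §6 we recover the link. A grading by $\pi_1M$ lets us do this even when the link group is not orderable.

## 2. Sheaves along a Legendrian isotopy

Let $k$ be a field. Local systems may have infinite rank. Sheaves on $L$ are extended by zero to $M$. We write $j$ for the inclusion of a link complement, and we identify local systems on $M\setminus L$ with those on $X$. If $K$ is a component of $L$, then $K'$ denotes the corresponding component of $L'$.

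### 2.1. Microlocalization

Let $D_L\subset D^b(k_M)$ consist of the complexes whose microsupport lies in the union of the zero section and the conormal bundle of $L$. Equivalently, their cohomology sheaves are locally constant on $L$ and on $M\setminus L$. For $F\in D_L$ put
$$\mu F=\mu hom(k_L,F)|_{\Lambda_L}.$$
This is the Fourier–Sato transform of the restriction of $F$ to a tubular neighbourhood of $L$ [KS, §§4.3–4.4]. Its stalk $\mu_pF$ at $p=(x,\xi)$ is the cohomology of $F$ at $x$ with supports in the normal half-space $\xi\ge0$.

Let $q:\Lambda_L\to L$ be the projection. The triangle for cohomology with supports gives a natural exact sequence of local systems on $\Lambda_L$:
$$\cdots\to\mathcal H^i\mu F\to q^{-1}\mathcal H^iF\to e^{-1}\mathcal H^iF\to\mathcal H^{i+1}\mu F\to\cdots. \tag{2.1}$$
The middle arrow restricts a germ at a point of $L$ to a nearby point off $L$. We record two consequences.

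**(M1)** If $F$ is supported on $L$, then $\mathcal H^i\mu F=q^{-1}\mathcal H^iF$. If $F|_L=0$, then $\mathcal H^{i+1}\mu F=e^{-1}\mathcal H^iF$.

**(M2)** If $\mathcal H^{i+1}\mu F=0$, then the quotient of $\mathcal H^iF$ by its subsheaf of sections supported on $L$ is a local system on $M$. If also $\mathcal H^i\mu F=0$, then $\mathcal H^iF$ is itself a local system on $M$.

### 2.2. Quantization

Reparametrize the Legendrian isotopy so that it is defined for $t\in\mathbb R$ and is stationary for $t\le1/3$ and for $t\ge2/3$. Extend it to a compactly supported contact isotopy, with homogeneous Hamiltonian $h_t$. Its *movie* is the conic Lagrangian submanifold
$$\widehat\Lambda=\{(\phi_t(p),\,t,\,-h_t(\phi_t(p)))\}\subset T^*(M\times\mathbb R)\setminus 0,$$
where $p$ ranges over the cone on $\Lambda_L$. The components of the movie are $\widehat\Lambda_K\cong\Lambda_K\times\mathbb R_{>0}\times\mathbb R$.

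Consider the locally bounded complexes on $M\times\mathbb R$ with microsupport in the union of $\widehat\Lambda$ and the zero section. By [GKS, Prop. 3.12], restriction to $t=0$ is an equivalence from this category to $D_L$, and restriction to $t=1$ is an equivalence to $D_{L'}$. This holds in any ambient manifold. Write $\widehat F$ for the extension of $F\in D_L$, and define
$$\Phi:D_L\xrightarrow{\ \sim\ }D_{L'},\qquad \Phi F=\widehat F|_{t=1}.$$
Near $t=0$ and near $t=1$, the complex $\widehat F$ is pulled back from $M$. Uniqueness of the extension gives the following properties.

**(Q1)** For a local system $\mathcal E$ on $M$, we have $\Phi\mathcal E=\mathcal E$ and $\Phi(F\otimes\mathcal E)=\Phi F\otimes\mathcal E$. Taking morphisms out of $k_M$ gives $H^*(M;\Phi F)\cong H^*(M;F)$.

**(Q2)** $\Phi$ maps $D_K$ onto $D_{K'}$ and commutes with restriction of scalars along field extensions. Concatenating isotopies composes the functors, and reversing an isotopy inverts the functor.

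The complex $\mu hom(\widehat{k_L},\widehat F)$ has locally constant cohomology on $\widehat\Lambda$ ([KS, Cor. 6.4.3]; see also [G, §6]). Parallel transport from $t=0$ to $t=1$ therefore gives the next property.

**(Q3)** If $\Phi k_L\cong k_{L'}$, there are isomorphisms of local systems
$$\theta_F:\mathcal H^i\mu F\to\phi^{-1}\mathcal H^i\mu\Phi F,$$
natural in $F$. At a point $p\in\Lambda_L$ they satisfy $\theta_{F\otimes\mathcal E}=\theta_F\otimes\ell_p$, where $\ell_p$ is transport along the projection to $M$ of the path $t\mapsto\phi_t(p)$.

For the last assertion, note that a local section of $\mathcal E$ gives a local morphism $\widehat F\to\widehat F\otimes\mathcal E$. These morphisms induce a map of local systems on $\widehat\Lambda$,
$$\mathcal H^i\mu hom(\widehat{k_L},\widehat F)\otimes\mathcal E\to\mathcal H^i\mu hom(\widehat{k_L},\widehat F\otimes\mathcal E),$$
which is the evident identification at both ends.

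## 3. The shift and the rank

A *test pair* consists of a point $z=(y,\eta)\in\widehat\Lambda$ and a function $f$ near $y$ such that $f(y)=0$, $df(y)=\eta$, and the graph of $df$ is transverse to $\widehat\Lambda$ at $z$. The associated *microstalk* is
$$m_{z,f}(\widehat F)=(R\Gamma_{\{f\ge0\}}\widehat F)_y .$$
In local coordinates we can write
$$T_z\widehat\Lambda=\{(v,w):v\in W,\ w|_W=Qv\}$$
for a subspace $W$ and a symmetric form $Q$ on $W$. Transversality means that $H_f=\operatorname{Hess}(f)|_W-Q$ is nondegenerate. We use the following two facts [KS, Props. 7.5.3 and 7.5.6].

* For fixed $z$, the complex $m_{z,f}(\widehat F)[\operatorname{ind}H_f]$ is independent of $f$ up to isomorphism.
* The isomorphism class of $m_{z,f}(\widehat F)$ is constant in a continuous family of test pairs.

**Lemma 3.1.** *For each component $K$ of $L$ there is an integer $d_K$, independent of $k$, such that*
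$$\mu_{\phi(p)}(\Phi F)\cong\mu_p(F)[d_K]\qquad\text{for all }F\in D_L,\ p\in\Lambda_K.$$
*It is even if and only if $\phi:\Lambda_K\to\Lambda_{K'}$ preserves orientation. Moreover, every microstalk of $\widehat F$ on $\widehat\Lambda_K$ is a shift of $\mu_pF$ by an amount independent of $F$.*

*Proof.* A test pair determines an isomorphism
$$T_z\widehat\Lambda\to T_y^*(M\times\mathbb R),\qquad (v,w)\mapsto w-\operatorname{Hess}(f)v,$$
namely projection to the fibre along the graph of $df$. Since $M\times\mathbb R$ is oriented, this gives an orientation $o_{z,f}$ of $T_z\widehat\Lambda$, which varies continuously in families.

The isomorphism is the identity on the annihilator of $W$, and it induces $-H_f:W\to W^*$ on the quotients. So for fixed $z$, the orientation $(-1)^{\operatorname{ind}H_f}o_{z,f}$ is independent of $f$.

The manifold $\widehat\Lambda_K$ is connected, and each test pair extends to a continuous family over a neighbourhood of $z$. Hence any two test pairs on $\widehat\Lambda_K$ are joined by finitely many moves of two kinds.

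* A continuous deformation preserves both the microstalk and the orientation.
* A change of $f$ at fixed $z$ shifts the microstalk by an integer independent of $F$ and $k$. It reverses the orientation exactly when that integer is odd.

Thus the two microstalks differ by a shift independent of $F$ and $k$. This shift is even exactly when the two test pairs define the same orientation of the orientable manifold $\widehat\Lambda_K$.

At $t=0$, choose positively oriented coordinates $(s,y_1,y_2)$ on $M$ with $K=\{y_1=y_2=0\}$ and $p=dy_1$ at the origin. Take $f=y_1+s^2+t^2$. The microstalk is then $\mu_pF$. Make the same choice at $t=1$ for $K'$ and $\phi(p)$, with $(t-1)^2$ in place of $t^2$. The microstalk there is $\mu_{\phi(p)}\Phi F$.

The two oriented local models are identical. So at both ends, $o_{z,f}$ is the same universal sign times the product of the orientation of the conormal torus with that of $\mathbb R_{>0}\times\mathbb R$. These two orientations of $\widehat\Lambda_K$ agree exactly when $\phi|_{\Lambda_K}$ preserves orientation. ∎

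We call $d_K$ the *shift* of the isotopy on $K$. Shifts add under concatenation. The proof computes $d_K$ from the germ of the movie along a single trajectory $t\mapsto\phi_t(p)$. In particular, shifts do not change when the isotopy is lifted to a covering space.

If $F\in D_L$ has finite-dimensional stalks, let $r(F)$ be the Euler characteristic of its stalk at a point off $L$. Let $\chi_K(F)=\chi(\mu_pF)$ for $p\in\Lambda_K$.

**Lemma 3.2.** *There are integers $c_K$ with the following property. If $F\in D_L$ has finite-dimensional stalks, then so does $\Phi F$, and*
$$r(\Phi F)=r(F)+\sum_K c_K\,\chi_K(F).$$

*Proof.* Consider the map $\Lambda_L\times[0,1]\to M$ sending $(p,t)$ to the base point of $\phi_t(p)$. Choose a regular value outside $L\cup L'$, and a small ball $U$ around it. Over $U\times\mathbb R$, the movie is a finite union of half conormal bundles of graphs $t=u_a(x)$.

Replace $U$ by a smaller ball, not necessarily concentric, on which any two of the $u_a$ are either identical or nowhere equal. Then $\widehat F$ is locally constant on each graph and on the complement of the graphs.

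Fix $x\in U$ and let $t$ run from $0$ to $1$. At each graph, the stalks just before, on, and just after the graph are related by maps $F_-\leftarrow F_0\to F_+$. The cones of these maps are, up to shift, the microstalks in the two conormal directions. A cone vanishes if its direction is not in $\widehat\Lambda$. Otherwise Lemma 3.1 identifies it with a shift of some $\mu_pF$, by an amount independent of $F$.

So the stalks remain finite-dimensional, and at each graph their Euler characteristic changes by a fixed integer combination of the $\chi_K(F)$. Summing over the graphs gives the formula. The stalks of $\Phi F$ on $L'$ are finite-dimensional by (2.1). ∎

**Lemma 3.3.** *If $\Phi k_K$ is supported on $K'$, then $d_K=0$ and $\Phi k_K\cong k_{K'}$.*

*Proof.* By (M1) and Lemma 3.1, $\Phi k_K\cong\mathcal N[d_K]$ for a rank one local system $\mathcal N$ on $K'$. By (Q1), $H^*(K';\mathcal N)[d_K]\cong H^*(S^1;k)$. A nontrivial rank one local system on a circle has no cohomology. So $\mathcal N$ is trivial and $d_K=0$. ∎

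## 4. Isotopies with zero shift

The next proposition needs no hypothesis on $M$.

**Proposition 4.1.** *Suppose that $d_K=0$ for one component $K$ of $L$. Then:*

1. *All shifts vanish, $\phi$ preserves orientation, and $\Phi k_L\cong k_{L'}$.*
2. *$\Phi$ restricts to an equivalence between local systems on $M\setminus L$ and local systems on $M\setminus L'$, both extended by zero.*
3. *$\phi$ takes meridians to meridians, up to sign.*

*Proof.* **Step 1: $\Phi$ and $\Phi^{-1}$ exchange rank one local systems on $K$ with those on $K'$.**

Let $\mathcal N$ be a rank one local system on $K$, and put $G=\Phi\mathcal N\in D_{K'}$. Since $d_K=0$, the complex $\mu G$ has rank one on $\Lambda_{K'}$ and lies in degree $0$. For every local system $\mathcal E$ on $M$, (Q1) gives
$$\operatorname{Hom}(\mathcal E,G[i])=\operatorname{Hom}(\mathcal E,\mathcal N[i])=0\qquad(i<0), \tag{4.1}$$
$$\operatorname{Hom}(G,\mathcal E[i])=\operatorname{Hom}(\mathcal N,\mathcal E[i])=0\qquad(i\le0). \tag{4.2}$$
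The case $i=0$ of (4.2) holds because $\mathcal E$ has no sections supported on $K$.

By (M2), $\mathcal H^iG$ is a local system on $M$ for $i\ne-1,0$. If the lowest nonzero cohomology sheaf had degree $i<-1$, the truncation map $\mathcal H^iG[-i]\to G$ would contradict (4.1). If the highest had degree $i>0$, the map $G\to\mathcal H^iG[-i]$ would contradict (4.2). So $G$ lies in degrees $-1$ and $0$.

By (M2) again, $\mathcal H^0G$ has a quotient $\mathcal E$ that is a local system on $M$ and agrees with $\mathcal H^0G$ off $K'$. The composite $G\to\mathcal H^0G\to\mathcal E$ is surjective on $\mathcal H^0$, and it vanishes by (4.2). Thus $\mathcal E=0$.

Off $K'$, therefore, $G$ lies in degree $-1$. Lemma 3.2 gives
$$c_K=r(G)\le0,$$
with equality only if $G$ is supported on $K'$.

Apply the same argument to the reversed isotopy and a rank one local system $\mathcal N'$ on $K'$. It gives $-c_K=r(\Phi^{-1}\mathcal N')\le0$. Hence $c_K=0$. So $\Phi\mathcal N$ is supported on $K'$ and $\Phi^{-1}\mathcal N'$ is supported on $K$. By (M1), both are rank one local systems in degree $0$.

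**Step 2: for $F\in D_L$, we have $F|_K=0$ if and only if $(\Phi F)|_{K'}=0$.**

Call a sheaf on $K$ a *test sheaf* if it is a rank one local system over some field extension of $k$. By (Q2), and by Step 1 applied over each extension, $\Phi$ matches the test sheaves on $K$ with those on $K'$. We also have $R\!\operatorname{Hom}(F,\mathcal N)=R\!\operatorname{Hom}(F|_K,\mathcal N)$. So it suffices to show that $A=F|_K$ vanishes whenever $R\!\operatorname{Hom}(A,\mathcal N)=0$ for all test sheaves $\mathcal N$.

View $A$ as a complex of $k[s^{\pm1}]$-modules. The residue field $\kappa$ at any prime ideal is a test sheaf, and $R\!\operatorname{Hom}(A,\kappa)$ is the $\kappa$-dual of $A\otimes^{\mathbf L}\kappa$. Vanishing at the maximal ideals shows that every nonzero Laurent polynomial acts invertibly on $H^*A$. Vanishing for $\kappa=k(s)$ then gives $A=0$.

**Step 3: conclusion.**

Let $J\neq K$ be another component of $L$. The complex $\Phi k_J$ is locally constant on the connected set $M\setminus J'$, and it vanishes on $K'$ by Step 2. So it is supported on $J'$. Lemma 3.3 now applies to every component, and together with Lemma 3.1 it gives (1). In particular, Steps 1 and 2 apply to every component.

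By (M1), a complex $F\in D_L$ has the form $j_!\mathcal L$ for a local system $\mathcal L$ exactly when $F|_L=0$ and $\mu F$ lies in degree $1$. Both $\Phi$ and $\Phi^{-1}$ preserve these conditions. This proves (2).

For (3), take $k=\mathbb Q$, and let $\mathcal N$ have monodromy $2$ on a component $J$. By (Q3) and (M1),
$$q^{-1}\mathcal N\cong\phi^{-1}q^{-1}\Phi\mathcal N.$$
So $q^{-1}\mathcal N$ has trivial monodromy along the $\phi$-preimage of the meridian of $J'$. That class is therefore a multiple of the meridian of $J$, and it is primitive. ∎

## 5. Making the shift zero

### 5.1. Components of infinite index

**Lemma 5.1.** *If $M=\mathbb R^3$, or if the image of $\pi_1K$ has infinite index in $\pi_1M$, then $d_K=0$.*

*Proof.* Let $\widetilde M\to M$ be the connected cover corresponding to the image of $\pi_1K$. It is noncompact, and $K$ lifts homeomorphically to a knot $\widetilde K$. The isotopy of $\Lambda_K$ lifts to a Legendrian isotopy of $\Lambda_{\widetilde K}$. This ends at a compact component of the conormal of the preimage of $K'$, that is, at $\Lambda_{\widetilde K'}$ for a knot $\widetilde K'$ over $K'$.

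The lifted isotopy projects into a compact set $C\subset\widetilde M$. Let $\widetilde F$ be the extension of $k_{\widetilde K}$ to $\widetilde M\times\mathbb R$. On $(\widetilde M\setminus C)\times\mathbb R$ it is locally constant and vanishes at $t=0$, so it vanishes identically there. Its restriction to $t=1$ is locally constant on the connected set $\widetilde M\setminus\widetilde K'$, and hence is supported on $\widetilde K'$.

The covering $\widetilde M\times\mathbb R\to M\times\mathbb R$ is proper on the support of $\widetilde F$. By [KS, Prop. 5.4.4], the direct image of $\widetilde F$ has microsupport in the union of $\widehat\Lambda_K$ and the zero section. It restricts to $k_K$ at $t=0$, so it is $\widehat{k_K}$. Thus $\Phi k_K$ is supported on $K'$, and Lemma 3.3 applies. ∎

A reader interested only in Theorem A, or in aspherical manifolds, can now go to §6.

### 5.2. Finite fundamental group

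Consider the unit sphere $S^n$ with $n\ge2$. For a suitable direction of the geodesic flow, its quantization at time $0\le t<\pi$ is the integral transform with kernel $k_{\{\operatorname{dist}(x,y)\le t\}}$ ([GKS, Examples 3.10 and 3.11]; see also [Ar]).

Compose two copies of the kernel for $t=\pi/2$. The stalk of the resulting kernel $\mathcal K_\pi$ at $(x,y)$ is the cohomology of the intersection of the closed hemispheres centred at $x$ and $y$. This intersection is contractible unless $y=-x$, in which case it is $S^{n-1}$. So there is a triangle
$$k_{S^n\times S^n}\to\mathcal K_\pi\to k_{\{y=-x\}}[1-n]\xrightarrow{+1}. \tag{5.1}$$
The first kernel produces constant complexes, whose microstalks vanish. Hence the flow for time $\pi$ shifts microstalks by $1-n$.

We also use the following theorem [ABDPR, Theorem 1.2], which rests on the work of many authors.

**(I)** *An orientation-preserving diffeomorphism of a closed oriented irreducible 3-manifold that fixes every free homotopy class of loops is isotopic to the identity.*

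**Lemma 5.2.** *Suppose that $M$ is closed, $\pi_1M$ is finite, and one shift $d_K$ is even. Then all shifts equal $d_K$. Moreover, there is a Legendrian isotopy with zero shifts from $\Lambda_L$ to the conormal of a link isotopic to $L'$.*

*Proof.* By geometrization, $M=S^3/\Gamma$ with $\Gamma\subset SO(4)$. The antipodal map preserves orientation and commutes with $\Gamma$. It therefore induces a diffeomorphism $a$ of $M$, which is isotopic to the identity by (I).

The geodesic flow for time $\pm\pi$ is the lift of $a$ to $S^*M$. It gives an isotopy from $\Lambda_{L'}$ to $\Lambda_{a(L')}$. By (5.1) and invariance under covers, its shift on every component is $\mp2$.

Append $|d_K|/2$ such isotopies, in the appropriate direction. The result ends at $\Lambda_{L'}$ or $\Lambda_{a(L')}$ and has zero shift on $K$. By Proposition 4.1 all its shifts vanish, so all the original shifts were equal to $d_K$. ∎

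### 5.3. Virtually infinite cyclic fundamental group

If $\pi_1M$ is virtually $\mathbb Z$, then $M$ is $S^1\times S^2$ or $\mathbb{RP}^3\#\mathbb{RP}^3$. Both are quotients of $S^2\times\mathbb R$ by isometries, and are foliated by the images of the spheres $S^2\times\{\mathrm{pt}\}$. Call a link *braided* if it is transverse to this foliation for some such presentation of $M$.

Consider the Hamiltonian on $T^*M$ given by the norm of the restriction of a covector to the leaf. Where it is nonzero, it is smooth and generates the geodesic flow in the $S^2$ factor. This *leafwise flow* is $2\pi$-periodic. It is defined on the conormal of a braided link, so it gives a Legendrian isotopy from that conormal to itself.

This loop has shift $-2$ on each component. To see this, isotope the link through braided links so that each component contains an arc $\{\mathrm{pt}\}\times I$. Along a trajectory starting over that arc, the movie is the product of an interval with the movie of a point in $S^2$. Now apply (5.1) twice, with $n=2$.

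We need two fibering theorems. In both, $X$ is a compact connected orientable 3-manifold with toroidal boundary.

**(F1)** [FV, Theorem 1.1] *Let $\omega\in H^1(X;\mathbb Z)$ be nonzero, and let $\mathcal E$ be the rank one $\mathbb Q(s)$-local system with monodromy $s^\omega$. If $H_1(X;\mathcal L\otimes\mathcal E)=0$ for every finite rank $\mathbb Q$-local system $\mathcal L$, then $\omega$ is represented by a fibration over $S^1$.*

**(F2)** (Hempel–Jaco; see [He, Ch. 11]) *Suppose that $X$ is irreducible and that $\pi_1X\to\mathbb Z/2*\mathbb Z/2$ is onto, with nontrivial finitely generated kernel. Then $X$ is a union of two twisted $I$-bundles along their common $\partial I$-bundle, and the fundamental group of this surface is the kernel.*

**Lemma 5.3.** *Suppose that $\pi_1M$ is virtually $\mathbb Z$ and all shifts are even. Then, after an isotopy of $L$, there is a Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$ with zero shifts.*

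*Proof.* By Proposition 4.1 we may assume that every shift is nonzero. By Lemma 5.1, every component of $L$ and of $L'$ then has infinite order in $\pi_1M$. It suffices to show that $L$ is braided. We can then cancel one shift by precomposing with a multiple of the leafwise loop, and apply Proposition 4.1.

*The case $M=S^1\times S^2$.* Take $k=\mathbb Q$. Let $\omega$ generate $H^1(M;\mathbb Z)$, and let $\mathcal E$ be the local system on $M$ with fibre $\mathbb Q(s)$ and monodromy $s^\omega$. If $B$ is a rational matrix and $n\ne0$, then $s^nB-1$ is invertible over $\mathbb Q(s)$. This has two consequences.

* A finite rank $\mathbb Q$-local system on $M$ or on $L'$ becomes acyclic after tensoring with $\mathcal E$.
* For a finite rank $\mathbb Q$-local system $\mathcal B$ on $M\setminus L'$, the group $H^i_c(M\setminus L';\mathcal B\otimes\mathcal E)=H_{3-i}(X';\mathcal B\otimes\mathcal E)$ vanishes for $i\ne1,2$. By the first point, it vanishes for all $i$ if $\mathcal B$ extends to a local system on $M$.

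Let $\mathcal L$ be a finite rank local system on $M\setminus L$, and put $G=\Phi j_!\mathcal L$. Its stalks are finite-dimensional by Lemma 3.2, and $\mu G$ lies in degree $1-d_K$ along $K'$. By (M2), $\mathcal H^iG|_{M\setminus L'}$ extends to a local system on $M$ unless $i=-d_K$ for some $K$. The hypercohomology spectral sequence now shows that
$$H^*(M;G\otimes\mathcal E)=H^*_c(M\setminus L';G\otimes\mathcal E)$$
is concentrated in the degrees $1-d_K$ and $2-d_K$. None of these equals $2$, because the shifts are even and nonzero. By (Q1),
$$H_1(X;\mathcal L\otimes\mathcal E)=H^2(M;j_!\mathcal L\otimes\mathcal E)\cong H^2(M;G\otimes\mathcal E)=0.$$

By (F1), $X$ fibres over $S^1$ in the class $\omega$. This class vanishes on meridians and is nonzero on each boundary torus, so the fibres meet $\partial X$ in meridians. The fibration therefore extends to $M$, with $L$ transverse to the fibres. The closed fibres are spheres, since $\omega:\pi_1M\to\mathbb Z$ is an isomorphism. An orientable sphere bundle over $S^1$ is trivial, so $L$ is braided.

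*The case $M=\mathbb{RP}^3\#\mathbb{RP}^3$.* Lift the isotopy to the double cover $S^1\times S^2$, and apply the previous case. It shows that the corresponding double cover of $X$ fibres over $S^1$, with fibre group $\ker(\pi_1X\to\pi_1M)$. So $X$ is irreducible and this kernel is finitely generated. The kernel is nontrivial because $b_1(X)>0$.

Apply (F2). The boundary circles of the splitting surface are null-homotopic in $M$, so they are meridians. The two $I$-bundle structures therefore extend over the tubular neighbourhood of $L$, with $L$ a union of $I$-fibres. The closed splitting surface is $\pi_1$-injective and has trivial image in $\pi_1M$, so it is a sphere.

Thus $M$ is a union of two twisted $I$-bundles over $\mathbb{RP}^2$, and $L$ is transverse to the associated foliation. The gluing map is a diffeomorphism of $S^2$, hence isotopic to an isometry. So $L$ is braided. ∎

## 6. Recovering the link

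**Proposition 6.1.** *Suppose that all shifts vanish. If $M$ is closed, then an orientation-preserving diffeomorphism of $M$ takes $L$ to $L'$. If $M$ is closed and irreducible, or $M=\mathbb R^3$, then $L$ and $L'$ are isotopic.*

Take $k=\mathbb Q$ and put $\psi=e\phi e^{-1}:\partial X\to\partial X'$. By Proposition 4.1, $\psi$ preserves orientation and takes meridians to meridians up to sign. Proposition 4.1, (M1) and (Q3) also give an equivalence $\mathcal L\mapsto\mathcal L'$ from local systems on $X$ to local systems on $X'$, together with a natural isomorphism
$$\theta:\mathcal L|_{\partial X}\cong\psi^{-1}(\mathcal L'|_{\partial X'}).$$
For $x=e(p)\in\partial X$, let $\ell_x$ be the path $\ell_p$ of (Q3), extended by short normal segments so that it runs from $x$ to $\psi(x)$.

If $M=\mathbb R^3$, we now add the point at infinity. This changes neither fundamental groupoids nor isotopy classes of links. So assume from here on that $M$ is closed.

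By prime decomposition,
$$X=X_1\#\cdots\#X_n\#Y,$$
where each $X_a$ is irreducible with nonempty toroidal boundary and $Y$ is closed. Decompose $X'$ in the same way.

### 6.1. The fundamental groupoid

**Lemma 6.2.** *The group $\Delta=\ker(\pi_1X\to\pi_1M)$ is left-orderable. Hence every unit of $k\Delta$ is a scalar multiple of a group element.*

*Proof.* Each $\pi_1X_a$ is left-orderable, because $X_a$ is irreducible and $b_1(X_a)>0$ ([HS]; [BRW, Theorem 1.1]). The normal subgroup $\Delta$ meets $\pi_1Y$ trivially, because $Y$ is also a summand of $M$. By the Kurosh subgroup theorem, $\Delta$ is a free product of a free group and subgroups of conjugates of the groups $\pi_1X_a$. Free products of left-orderable groups are left-orderable. The assertion about units is the standard consequence of orderability, which goes back to Higman [Hi]. ∎

For $x,y\in\partial X$, let $\Pi(x,y)$ be the set of homotopy classes of paths in $X$ from $x$ to $y$. Let $\Pi'(x,y)$ be the set of classes of paths in $X'$ from $\psi(x)$ to $\psi(y)$. Write $\bar g$ for the class in $M$ of a path $g$.

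**Lemma 6.3.** *There is an isomorphism of groupoids $\beta:\Pi\to\Pi'$ that agrees with $\psi$ on paths in $\partial X$ and satisfies*
$$\overline{\beta(g)}=\ell_y\,\bar g\,\ell_x^{-1}\qquad\text{for } g\in\Pi(x,y). \tag{6.1}$$

*Proof.* By Yoneda's lemma, the natural transformations $\mathcal L_x\to\mathcal L_y$ between fibre functors form the vector space $k\Pi(x,y)$. So the rule
$$\theta_y\circ g=\alpha(g)\circ\theta_x$$
defines an isomorphism of $k$-linear categories $\alpha:k\Pi\to k\Pi'$. It agrees with $\psi$ on boundary paths, because $\theta$ is a map of local systems.

Write $\alpha(g)=\sum_h c_h\,h$. Apply the defining rule to $\mathcal L\otimes\mathcal E$, where $\mathcal E$ is a local system on $M$. By (Q1) and (Q3),
$$\sum_h c_h\,h\otimes\bar h=\sum_h c_h\,h\otimes\ell_y\bar g\ell_x^{-1}$$
as maps $\mathcal L'_{\psi(x)}\otimes\mathcal E_{\psi(x)}\to\mathcal L'_{\psi(y)}\otimes\mathcal E_{\psi(y)}$. Take $\mathcal L'$ and $\mathcal E$ to be the regular representations of $\pi_1X'$ and $\pi_1M$. It follows that $\bar h=\ell_y\bar g\ell_x^{-1}$ whenever $c_h\ne0$.

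Fix one such $h$. Then $h^{-1}\alpha(g)$ lies in $k\Delta'$, where $\Delta'=\ker(\pi_1X'\to\pi_1M)$. The same reasoning applied to $g^{-1}$ shows that its inverse $\alpha(g^{-1})h$ also lies in $k\Delta'$. By Lemma 6.2, $\alpha(g)$ is a nonzero scalar multiple of a single path class $\beta(g)$. The map $\beta$ is multiplicative and bijective because $\alpha$ is. ∎

### 6.2. The summands

We use the following case of Waldhausen's theorem [Wa, Theorem 6.1].

**(W)** *Consider a map between compact connected orientable irreducible 3-manifolds with nonempty incompressible boundary. If it is an isomorphism on $\pi_1$ and restricts to a diffeomorphism of the boundaries, then it is homotopic rel boundary to a diffeomorphism.*

**Lemma 6.4.** *After renumbering, $\psi$ extends to orientation-preserving diffeomorphisms $h_a:X_a\to X_a'$ that induce $\beta$ on $\pi_1X_a$.*

*Proof.* A boundary torus $T$ is compressible in $X$ exactly when its summand is a solid torus. By Lemma 6.3, $\psi$ matches the kernel of $\pi_1T\to\pi_1X$ with the corresponding kernel for $\psi(T)$. So it matches the solid torus summands and extends over them. These extensions induce $\beta$, because the fundamental group of a solid torus is carried by its boundary.

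Now let $x$ lie on an incompressible torus $T\subset\partial X_a$, and put $P_x=\pi_1(X_a,x)\subset\pi_1(X,x)$. This group is freely indecomposable, by Stallings' proof of Kneser's conjecture [He, Theorem 7.1].

By Kurosh's theorem, any freely indecomposable subgroup containing $\pi_1(T,x)\cong\mathbb Z^2$ lies in a conjugate of one of the free factors. That conjugate meets $P_x$ nontrivially, so it equals $P_x$. Thus $P_x$ is the largest freely indecomposable subgroup containing $\pi_1(T,x)$. It follows that $\beta(P_x)=P'_{\psi(x)}$.

Distinct nontrivial factors of a free product are not conjugate, and each is its own normalizer. So a path $g$ from $x$ to $y$ conjugates $P_x$ to $P_y$ exactly when $x$ and $y$ lie on the same summand and $g$ is homotopic into that summand. Therefore $\beta$ matches the remaining summands and restricts to isomorphisms of their groupoids.

Since $X_a'$ is aspherical, $\psi|_{\partial X_a}$ extends to a map $X_a\to X_a'$ inducing $\beta$. By (W), we may take this map to be a diffeomorphism. It preserves orientation because $\psi$ does. ∎

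### 6.3. Proof of Proposition 6.1

Fill the boundary tori of $X_a$ along their meridians. This gives a closed manifold $M_a$ containing a link $L_a$, and
$$(M,L)=(M_1,L_1)\#\cdots\#(M_n,L_n)\#Y,$$
where the sums are taken away from the links. The same holds for $(M,L')$.

Since $\psi$ preserves meridians up to sign, each $h_a$ extends to an orientation-preserving diffeomorphism $(M_a,L_a)\to(M_a',L_a')$. Uniqueness of the oriented prime decomposition of $M$ [Mi] then gives an orientation-preserving diffeomorphism $Y\to Y'$. Taking connected sums, we obtain an orientation-preserving diffeomorphism
$$h:(M,L)\to(M,L').$$

Now suppose that $M$ is irreducible. If every $M_a$ is a sphere, then $L$ lies in a ball $B$. By the disc theorem, the orientation-preserving embedding $h|_B$ is isotopic to the inclusion. So $L'=h(L)$ is isotopic to $L$. This case includes $M=S^3$, and hence $\mathbb R^3$.

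Otherwise, say $M_1\not\cong S^3$. By irreducibility, the other summands together fill a ball in $M$, and we can choose $h$ to agree with $h_1$ outside that ball. The map $\pi_1X_1\to\pi_1M$ is onto, and $h_1$ induces $\beta$. So (6.1) shows that $h$ fixes every free homotopy class of loops in $M$. By (I), $h$ is isotopic to the identity. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Isotopic links have Legendrian isotopic conormals. Conversely, every Legendrian isotopy between link conormals in $S^*\mathbb R^3$ has zero shifts, by Lemma 5.1. Apply Proposition 6.1. ∎

**Proof of Theorem B.** Suppose first that $\pi_1M$ is neither finite nor virtually $\mathbb Z$. Then every cyclic subgroup has infinite index, so all shifts vanish by Lemma 5.1. Lemma 3.1 shows that the isotopy is oriented, and Proposition 6.1 gives (1) in this case. A closed aspherical 3-manifold is irreducible and its fundamental group is of this kind. This proves (2).

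In the remaining cases of (1), an oriented isotopy has even shifts by Lemma 3.1. Lemma 5.2 or Lemma 5.3 replaces it by an isotopy with zero shifts, changing the links only by isotopy. Apply Proposition 6.1.

The first assertion of (3) follows from Lemmas 3.1 and 5.2. For the second, suppose that $L,L',L''$ are pairwise non-isotopic and have Legendrian isotopic conormals. The manifold $M$ is irreducible. By (1) and the first assertion, isotopies from $\Lambda_L$ to $\Lambda_{L'}$ and from $\Lambda_{L'}$ to $\Lambda_{L''}$ must both reverse the orientation of every component. Their concatenation is oriented, which contradicts (1). ∎

**Proof of Theorem C.** (1) Write $L(7,2)$ as the quotient of $S^3\subset\mathbb C^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^2z_2)$, where $\zeta=e^{2\pi i/7}$. Let $C_1=\{z_2=0\}$ and $C_2=\{z_1=0\}$, and let $K_1,K_2$ be their images.

Identifying vectors with covectors, we have $\Lambda_{C_1}=\{(x,v):x\in C_1,\ v\in C_2\}$. The geodesic flow for time $\pi/2$ is $(x,v)\mapsto(v,-x)$, which carries $\Lambda_{C_1}$ to $\Lambda_{C_2}$. The flow descends to the quotient, so $\Lambda_{K_1}$ and $\Lambda_{K_2}$ are Legendrian isotopic.

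Both knots generate $H_1(L(7,2))=\mathbb Z/7$, and $[K_1]=\pm2[K_2]$. Their self-linking numbers in $\frac17\mathbb Z/\mathbb Z$ are therefore nonzero and differ by a factor of $4$. A diffeomorphism preserves the linking form up to sign, and $4\not\equiv\pm1\pmod 7$. So no diffeomorphism takes $K_1$ to $K_2$.

(2) The leafwise flow of §5.3 for time $\pi$ agrees with the lift of the orientation-reversing diffeomorphism $\mathrm{id}\times(-\mathrm{id})$ of $S^1\times S^2$. It therefore carries the conormal of a closed braid to that of its mirror image.

Let $K$ be the closure of the four-strand braid $\sigma_1^3\sigma_2\sigma_3$, which is a knot. Exponent sum defines a homomorphism from the mapping class group of the four-punctured sphere to $\mathbb Z/6$. Indeed, that group is the quotient of the braid group by the relators $\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1$ and $(\sigma_1\sigma_2\sigma_3)^4$, whose exponent sums are $6$ and $12$. The monodromies of $K$ and of its mirror image have exponent sums $5$ and $-5$.

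Suppose that an orientation-preserving diffeomorphism takes $K$ to its mirror image. It preserves the generator of $H^1(S^1\times S^2)$ up to sign. A fibration in a given cohomology class is unique up to isotopy, so one of the following holds.

* The two monodromies are conjugate by an orientation-preserving map of the fibre.
* One is conjugate to the inverse of the other by an orientation-reversing map of the fibre.

In either case the exponent sums agree modulo $6$. This is impossible, since $5\not\equiv-5\pmod 6$. ∎
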